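\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\F}{\mathcal F}
\newcommand{\KF}{K_{\mathcal F}+\Delta}
\newcommand{\NE}{\overline{NE}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Proj}{Proj}

\title{A logarithmic cone theorem for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a logarithmic form of the cone theorem for foliated pairs of any rank $r$ on any normal projective variety. A negative extremal ray which does not come from the non-log canonical locus is spanned by a tangent rational curve of one of two kinds. Either the curve avoids all the non-klt centres which do not contain it and has length at most $r+1$, or it meets them at a single point of its normalization and has length at most $1$. As an application, Mori hyperbolic log canonical foliations have nef canonical class.
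\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\bb C$. Let $X$ be a normal projective variety and let $(\F,\Delta)$ be a foliated pair of rank $r\geq 1$ on $X$. Thus $\Delta\geq 0$ is an $\bb R$-divisor and $\KF$ is $\bb R$-Cartier. The length of a curve $L$ is $-(\KF)\cdot L$.

Spicer's cone theorem \cite[Theorem 1.1]{Spi} concerns canonical, non-dicritical pairs of co-rank 1 on $\bb Q$-factorial klt threefolds. It says that the negative extremal rays of $\NE(X)$ are locally discrete and are spanned by tangent rational curves of length at most $6$; see also \cite{CS21}. Cone theorems have also been proved in rank 1 \cite{BM,CS23}, for algebraically integrable foliations \cite{ACSS,CHLX}, and for co-rank 1 foliations with local first integrals \cite{CS26}.

Our subject is the position of the extremal curve with respect to the singularities and the invariant subvarieties of $\F$. For usual pairs, Lu--Zhang \cite{LZ}, Svaldi \cite{Sva} and Fujino \cite{Fuj} showed that a failure of nefness is always explained by an affine line in an open log canonical stratum. Fujino and Hashizume \cite{FH} obtained the length bound $1$ for lines which reach the non-klt locus. For foliations the closest result is the nefness criterion of Spicer and Svaldi \cite{SS}, in co-rank 1 on klt threefolds. These proofs rely on the minimal model program.

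A {\bf non-klt centre} (respectively {\bf non-lc centre}) of $(\F,\Delta)$ is the centre of a divisor $E$ of discrepancy $\leq-\epsilon(E)$ (respectively $<-\epsilon(E)$). Invariant divisors and strata of simple singularities are non-klt centres, and there may be infinitely many of them. Let $Z_{-\infty}$ be the closed cone spanned by the curves contained in non-lc centres. Our main result is the following:

\begin{theorem}\label{main}
Let $(\F,\Delta)$ be a foliated pair of rank $r$ on a normal projective variety $X$. Then
\[\NE(X)=\NE(X)_{\KF\geq 0}+Z_{-\infty}+\sum \bb R_+[L_i],\]
where the rays $\bb R_+[L_i]$ are locally discrete in the half space $\KF<0$, and each $L_i$ is a rational curve tangent to $\F$ of one of the following types:
\begin{enumerate}
\item[(I)] $L_i$ is disjoint from every non-klt centre which does not contain it, and
\[0<-(\KF)\cdot L_i\leq r+1;\]
\item[(II)] exactly one point of the normalization of $L_i$ maps into the union of the non-klt centres which do not contain $L_i$, and
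\[0<-(\KF)\cdot L_i\leq 1.\]
\end{enumerate}
If a negative extremal ray $R\not\subset Z_{-\infty}$ is spanned by a curve lying in a non-klt centre $W$, then it is spanned by a curve of type \textup{(I)} or \textup{(II)} lying in $W$.
\end{theorem}

No hypothesis is made on the singularities of $X$ or of $(\F,\Delta)$. Under the hypotheses of \cite{Spi} we have $Z_{-\infty}=0$, and the bound $6$ becomes $3$ in type (I) and $1$ in type (II). In type (II) the special point can also be prescribed, see Theorem \ref{lines}.

Both bounds are sharp in every rank. Let $\F$ be given by the projection $\bb P^r\times Y\to Y$, with $Y$ smooth. If $\Delta=0$ then lines have length $r+1$. If $\Delta$ is the pull back of $r$ general hyperplanes then lines have length $1$, and no curve in their ray is of type (I).

The theorem at once extends the criterion of \cite{SS} to all ranks and dimensions:

\begin{corollary}[Foliated Mori hyperbolicity]
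Suppose that $\KF$ is nef on every non-lc centre, for instance that $(\F,\Delta)$ is log canonical. If $\KF$ is not nef, then there is a non-constant morphism $\bb A^1\to X$ tangent to $\F$ whose image is contained in every non-klt centre that it meets.
\end{corollary}

The proof has three parts.
\begin{enumerate}
\item We bound from below the dimension of a space of ruled surfaces which contain a given curve and whose rulings are tangent to $\F$ (Theorem \ref{key}). One may impose contact conditions along any divisor $E$ over $X$, at a cost proportional to its foliated log discrepancy. If the bound failed, the Harder--Narasimhan slopes of ideals along the curve would produce a non-lc centre containing it.
\item Conditions along non-klt centres cost nothing. This confines the rulings to a minimal intersection of such centres, and breaking them gives the cone decomposition and type (I).
\item If a curve of the ray in this intersection meets a further centre, we choose one with the greatest contact per unit degree. The Hodge index theorem shows that all its ruled surfaces map onto the curve itself. Counting rational functions on $\bb P^1$ then gives type (II).
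\end{enumerate}

Guo and Xie \cite{GX} introduced the construction of rational curves from weighted jets on the affine cone, for the canonical class of a smooth variety. From them we take the use of the harmonic sum, which goes back to Demailly \cite{Dem}, and the observation that a jet of large slope is a polynomial. Related methods give a logarithmic bend and break for pairs in \cite{CT}. The count which yields the constant $r+1$ adapts an idea of Jovinelly, Lehmann and Riedl \cite{JLR}; see \cite[\S 3.1]{Dan} for the optimal constant in Miyaoka's foliated bend and break.

We use neither a resolution of foliation singularities nor a contraction theorem. The one deep recent input is the envelope property for normal varieties \cite{Wu,FHX}, which is needed only for type (II).

\section{Set up and basic results}

Fix an embedding $X\subset\bb P^N$, with coordinates $y_0,\dots,y_N$, hyperplane class $H$ and affine cone $\hat X$. Put $n=\dim X$. Let $U$ be the locus where $X$ and $\F$ are smooth. Its complement has codimension at least 2.

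\subsection{Log discrepancies}
For a prime divisor $E$ over $X$ let $\epsilon(E)$ be $0$ if $E$ is invariant and $1$ otherwise, and put
\[A(E)=a(E,\F,\Delta)+\epsilon(E).\]
If $E\subset X$ then $a(E,\F,\Delta)$ is minus its coefficient in $\Delta$. Non-klt and non-lc centres correspond to $A(E)\leq0$ and $A(E)<0$.

For an $r$-tuple $a$ of non-zero rational functions put
\[\omega_a=(d\log a_1\wedge\dots\wedge d\log a_r)|_\F,\qquad D_a=\dv(\omega_a)+\Delta.\]
If $\omega_a\neq0$ then $D_a$ is $\bb R$-Cartier, so $v(D_a)$ is defined for every real valuation $v$ of $\bb C(X)/\bb C$. If $\omega_a=0$ we set $v(D_a)=\infty$.

\begin{lemma}\label{frame}
Let $E$ be a divisor over $X$. There are rational functions $z_1,\dots,z_r$ and commuting rational vector fields $\theta_1,\dots,\theta_r$ in $\F$, regular and tangent to $E$ at its generic point, with $\theta_iz_j=\delta_{ij}z_j$. Moreover
\[-A(E)=\ord_E(D_z)=\min_a\ord_E(D_a).\]
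\end{lemma}
\begin{proof}
On a normal model containing $E$ the foliation is smooth at the generic point of $E$. Choose functions $z_i$ there whose differentials form a basis of its dual. Take them to be units, except that $z_1$ is an equation of $E$ if $E$ is not invariant. The vector fields dual to the $d\log z_i$ have the stated properties. On this model $\omega_z$ has order $-\epsilon(E)$ along $E$, which says that $\ord_E(D_z)=-A(E)$. Finally, $\omega_a=\det(\theta_ia_j/a_j)\,\omega_z$, and the determinant is regular along $E$.
\end{proof}

\begin{lemma}\label{nonlc}
Let $v$ be a real valuation of $\bb C(X)/\bb C$. Suppose that
\begin{enumerate}
\item for some basis $\partial_1,\dots,\partial_n$ of rational vector fields, the numbers $v(\partial_ig/g)$, $g\in\bb C(X)^*$, are bounded below; and
\item there is $\ve>0$ with $v(D_a)\geq\ve$ for all $a$.
\end{enumerate}
Then the centre of $v$ is contained in a non-lc centre.
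\end{lemma}
\begin{proof}
For an $n$-tuple $g$ let $j(g)=v(\det(\partial_ig_k/g_k))$. By (1) we can choose $g$ with $j(g)<\inf j+\ve$. Write $g_I$ for its subtuples of size $r$ with $\omega_{g_I}\neq0$. Take a resolution $Y\to X$ with an snc divisor supporting the $\dv(g_k)$ and the pull backs of the $D_{g_I}$, and on which the $\omega_{g_I}$ generate an invertible sheaf. Let $o\in Y$ be the centre of $v$, and let $\omega_{g_J}$ generate this sheaf at $o$.

Let $E_1,\dots,E_s$ be the components through $o$. Choose $z_1,\dots,z_n\in\mc O_{Y,o}$ whose differentials form a basis of $\Omega_{Y,o}$, such that $z_i$ defines $E_i$ for $i\leq s$ and is a unit for $i>s$. Then $d\log g=P\,d\log z$ for a matrix $P$ regular at $o$, and
\[\sum_{i\leq s}v(z_i)\ord_{E_i}(\det P)\leq v(\det P)=j(g)-j(z)<\ve.\]
The entries of $\det P\cdot\bigwedge^rP^{-1}$ are, up to sign, minors of $P$. So for any $a$, the form $\det P\cdot\omega_a$ is a multiple of $\omega_{g_J}$ by a function regular at the generic point of $E_i$. Lemma \ref{frame} gives $-A(E_i)\geq\ord_{E_i}(D_{g_J})-\ord_{E_i}(\det P)$. Hence
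\[-\sum_{i\leq s} v(z_i)A(E_i)>v(D_{g_J})-\ve\geq0,\]
and $A(E_i)<0$ for some $i$.
\end{proof}

\subsection{Tangent curves}
An arc in $\hat X\setminus 0$ is {\bf leafwise} if it projects into a leaf of $\F|_U$. Let $J_k$ be the closure of the set of $k$-jets of leafwise arcs, in the space of $k$-jets of $\bb A^{N+1}\setminus0$. Let $\mf P$ be the ideal of differential polynomials in $y_0,\dots,y_N$ which vanish on all leafwise arcs. Its elements of order at most $k$ define $J_k$. By the Ritt--Raudenbush theorem \cite[Chapter VII]{Kap}, $\mf P$ is the radical of a finitely generated differential ideal. The set of solutions of $\mf P$ is stable under reparametrization and under multiplication by units.

\begin{defn}
A curve $L\subset X$ is {\bf tangent} to $\F$ if a local parametrization of $L$, lifted to $\hat X\setminus0$, satisfies $\mf P$. Equivalently, all its jets are limits of jets of curves in leaves.
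\end{defn}

Every component of a limit of tangent curves is tangent. Indeed, after base change and normalization the family is smooth at a general point of the component, so a parametrization there is a limit of parametrizations of nearby members.

\begin{remark}
For curves meeting $U$ this is the usual notion. In general, any local holomorphic first integral is constant on a tangent curve.

In particular, for a non-dicritical co-rank 1 foliation on a threefold, a tangent curve is tangent in the sense of \cite{Spi}. To see this, suppose that no divisor dominating $L$ is invariant. By \cite{Cano} there is a resolution with simple singularities on which the preimage $G$ of $L$ is an snc divisor. No curve dominating $L$ lies in the singular locus or in a leaf, since its blow up would be invariant. So near a general fibre of $G\to L$ the foliation is smooth and transverse to $G$, and the fibres lie in leaves by non-dicriticality. The local first integrals which restrict on $G$ to a fixed coordinate of $L$ then glue, and descend to $X$. The result is not constant on $L$.
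\end{remark}

\subsection{Breaking polynomial curves}
Let $\bb K\supset\bb C$ be algebraically closed and let $x\in\hat X(\bb K)\setminus0$. A {\bf polynomial curve} at $x$ is a solution $\gamma\in\bb K[t]^{N+1}$ of $\mf P$ with $\gamma(0)=x$ whose entries have no common root. It defines, and is determined by, a morphism $\bb P^1\to X_{\bb K}$. A {\bf degeneration} of an irreducible family of polynomial curves is a limit of the cycles of its general members. The components of a degeneration are tangent rational curves, and we count them with multiplicity.

\begin{lemma}\label{break}
An irreducible family $B$ of polynomial curves at $x$ has a degeneration with at least $(\dim B-n)/(r+1)$ components.
\end{lemma}
\begin{proof}
We may assume that all members have the same degree $e$. Choose $D$ with $\binom{De+r}{r}<\binom{D+r+1}{r+1}$, and put $k=De$. For general $y\in U$, let $V_y$ be the space of forms of degree $D$ whose restriction to the leaf through $y$ vanishes to order $>k$ at $y$. Its codimension is at most $\binom{k+r}r$. The closure $G$ of the set of the $V_y$ in the Grassmannian has dimension at most $n$.

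As $G$ is proper, every jet in $J_k$ is annihilated by some $V\in G$. Since $k=De$, every member of $B$ lies in the zero set of some $V\in G$. So there is an irreducible subfamily $B'$ of dimension at least $\dim B-n$ lying in the zero set of a single $V$. The variety $P$ which it sweeps out imposes fewer than $\binom{D+r+1}{r+1}$ conditions on forms of degree $D$. Hence $\dim P\leq r$.

We show by induction on the degree $e$ that any irreducible family $B'$ in $P$ has a degeneration with at least $\dim B'/(r+1)$ components. This is clear if $e=0$. We may assume that $B'$ is stable under $t\mapsto ct$, so that its closure in the space of polynomials contains the constant $x$. The coefficient of $t^e$ maps this closure to the cone over $P$. Its zero locus therefore has a component of dimension at least $\dim B'-r-1$.

Write the general member of this component as $g\gamma_1$, where $\gamma_1$ is a polynomial curve at $x$ and $g$ is a scalar polynomial with $s$ distinct roots. The $\gamma_1$ form a family of dimension at least $\dim B'-r-1-s$. As members of $B'$ tend to $g\gamma_1$, a curve breaks off at each root of $g$ and at $t=\infty$. By induction we obtain at least
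\[s+1+\frac{\dim B'-r-1-s}{r+1}\geq\frac{\dim B'}{r+1}\]
components.
\end{proof}

\subsection{Valuation ideals}
For a divisor $E$ over $X$ put $\mf q_j=\mf q_j(E)=\{\ord_E\geq j\}\subset\mc O_X$. Let $X^{\rm an}$ be the compact space of semivaluations on $X$ which are trivial on $\bb C$. A Fubini--Study function on $X^{\rm an}$ is one of the form $v\mapsto\frac1j\max_i(c_i-v(s_i))$, where $c_i\in\bb Q$ and the $s_i\in H^0(X,\mc O(j))$ are finitely many sections without common zero. We use the envelope property of Boucksom and Jonsson in the following equivalent form, see \cite[\S5]{BJ}.

\begin{theorem}[{\cite[Theorem 7.1]{Wu}, \cite{FHX}}]\label{envelope}
Let $X$ be normal and projective, and let $g$ be a continuous function on $X^{\rm an}$. Then the supremum $P(g)$ of the Fubini--Study functions $\leq g$ is continuous.
\end{theorem}

For smooth $X$ the next lemma follows from \cite{ELS}.

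\begin{lemma}\label{uniform}
Suppose that the centre of $E$ is a closed point, and let $\ve>0$. For all sufficiently divisible $l$ we have
\[\tfrac1j\,v(\mf q_j)\geq(1-\ve)\,\tfrac1l\,v(\mf q_l)\qquad\text{for all }j\geq1\text{ and }v\in X^{\rm an}.\]
\end{lemma}
\begin{proof}
Let $\psi(v)=\sup\frac1j(\ord_E(s)-v(s))$, over all $j\geq 1$ and all non-zero $s\in H^0(X,\mc O(j))$. Choose $T$ with $\ord_E(s)\leq Tj$ for all such $s$, and a resolution $Y$ containing $E$. If $\tilde v\in Y^{\rm an}$ lifts $v$ then $\psi(v)\leq T\max(0,1-\tilde v(E))$. The maximum of the right hand side over all lifts is upper semicontinuous on $X^{\rm an}$ and vanishes at $\ord_E$. So there is a continuous $g\geq\max(\psi,0)$ with $g(\ord_E)\leq\ve/2$.

We have $P(g)\geq\psi$. By Theorem \ref{envelope} and Dini's lemma there is a Fubini--Study function $\varphi$ with $\psi-\ve/2\leq\varphi\leq g$. Let $s_i$ be the sections defining it, and let $l$ be divisible by all the non-zero numbers $\ord_E(s_i)$.

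By homogeneity we may assume that $v(\mf q_l)=l$. Then $v(s_i)\geq\ord_E(s_i)$ for all $i$. So $\varphi(v)\leq\varphi(\ord_E)\leq\ve/2$, and $\psi(v)\leq\ve$. Since $\mf q_j$ contains the $j$-th power of the ideal of a point, $\mf q_j\otimes\mc O(j)$ is globally generated. Hence $v(\mf q_j)\geq(1-\ve)j$.
\end{proof}

Let $E$ be centred at a closed point $z$, and let $f:C\to X$ be a non-constant map from a smooth projective curve. For $p\in C$ put
\[\phi_p(E)=\inf_j\tfrac1j\ord_p(f^*\mf q_j).\]
By Lemma \ref{uniform} this is positive exactly when $f(p)=z$. If $f$ is the normalization of a curve $L$, we put $\phi_E(L)=\sum_p\phi_p(E)$ and $\mf q_l\cdot L=\sum_p\ord_p(f^*\mf q_l)$. We extend both linearly to cycles. For $l$ as in the lemma,
\begin{equation}\label{approx}
(1-\ve)\tfrac1l\,\mf q_l\cdot L\leq\phi_E(L)\leq\tfrac1l\,\mf q_l\cdot L.
\end{equation}
The condition $\mf q_l\cdot Z\geq c$ is closed on the Chow variety of effective $1$-cycles of a given degree. Indeed, let $G$ be the exceptional divisor of the blow up of $\mf q_l$. As $-G$ is relatively ample, these $Z$ are the images of the effective cycles on the blow up with the given $H$-degree and with $G$-degree at least $c$, and such cycles form a projective family.

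\section{Ruled deformations of a curve}\label{s_ruled}

Fix a non-constant map $f:C\to X$ from a smooth projective curve. Put $d=\deg f^*H$, $K=\bb C(C)$ and $\bb F=\bb C(C\times X)$, and choose a lift $x\in\hat X(K)\setminus 0$ of $f$. We identify $C$ with the graph of $f$. Let $\mc O$ be the sheaf of rings on $C$ with stalks $\mc O_p=\mc O_{C\times X,(p,f(p))}$. Let $\mc O_\eta$ be its generic stalk and $\mc I\subset\mc O$ the ideal of the graph. We write $\varpi$ for a local parameter of $C$ at the point under discussion.

\subsection{Anchors}
Let $p\in C$, let $E$ be a divisor over $X$ whose centre contains $f(p)$, and let $m\in\bb Q_{>0}$. Let $\zeta_p$ be the monomial valuation of $\bb F$ given by $\zeta_p(\sum a_i\varpi^i)=\min(m\ord_E(a_i)+i)$ for $a_i\in\bb C(X)$. Put
\[\mc R_p=\{a\in\mc O_p[\varpi^{-1}]:\zeta_p(a)\geq0\}=\sum_{j\geq0}\varpi^{-\lfloor mj\rfloor}\mf q_j\mc O_p.\]

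\begin{defn}
The triple $(p,E,m)$ is an {\bf anchor} if the elements of $\mc R_p$ are integral over $\mc O_p[\varpi^{-M}\mc I]$ for some $M$. Its {\bf cost} is $mA(E)$.
\end{defn}

\begin{lemma}\label{anchors}
The triple $(p,E,m)$ is an anchor in either of the following cases:
\begin{enumerate}
\item the centre of $E$ contains $f(C)$;
\item the centre of $E$ is $f(p)$, and $m<\phi_p(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be a real valuation of $\bb F$ which is non-negative on $\mc O_p[\varpi^{-M}\mc I]$, with $M$ large. We need $v(\mf q_j)\geq mj\,v(\varpi)$. For any ideal $\mf b\subset\mc O_{X,f(p)}$ we have
\[v(\mf b)\geq\min(\ord_pf^*\mf b,M)\,v(\varpi).\]
In case (2), apply this to $\mf b=\mf q_l$ and use Lemma \ref{uniform}. In case (1), apply it to the prime ideal $\mf b$ of $f(C)$. As $X$ is normal there are constants $c,c'$ with $\mf q_{cj}\subset\mf b^{(j)}$ and $\mf b^{(c'j)}\subset\mf b^j$ for all $j$, by the theorems of Izumi--Rees \cite{Rees} and Swanson \cite{Swa}. So $M\geq cc'm$ suffices.
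\end{proof}

Fix finitely many anchors $(p,E_p,m_p)$ at distinct points. Fix also a {\bf level}, that is, a positive integer $l$ with $lm_p\in\bb Z$ for all $p$. Put
\[\delta=-\deg f^*(\KF)-\sum m_pA(E_p).\]

\subsection{Ruled deformations}
Let $\pi:C'\to C$ be a finite cover by a smooth curve and let $\Lambda=\sum\Lambda_ww$ be a divisor on $C'$. Let $S_\Lambda\to C'$ be the ruled surface with generic fibre $\bb P^1_t$ and with fibre coordinate $\varpi_w^{\Lambda_w}t$ near $w$. Its sections $C_0=\{t=0\}$ and $C_\infty=\{t=\infty\}$ are disjoint, and $C_0\sim C_\infty+\Lambda$.

\begin{defn}
A {\bf ruled deformation} of $f$ of {\bf slope} $\tau>0$ consists of a cover $\pi$, a divisor $\Lambda$ of degree $\tau\deg\pi$, and a non-constant polynomial curve $\gamma$ at $x$ defined over $\bb C(C')$, such that
\begin{enumerate}
\item the induced map $\Psi:S_\Lambda\dashrightarrow X$ is a morphism near $C_0$; and
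\item for each anchor, $\Psi^*\mf q_l(E_p)$ is divisible by $\varpi^{lm_p}$ along the fibres over $p$.
\end{enumerate}
\end{defn}

We write $S\to S_\Lambda$ for any resolution of $\Psi$ on which the ideals under discussion become invertible or zero. Let $\Phi$ be the class of a fibre, and let $\xi$ be the pull back of $C_0/\deg\pi$. Then $\xi$ is nef and big, $\xi-\tau\Phi$ is effective, $\xi\cdot\Phi=1$ and $\Psi_*\xi=f_*C$.

\begin{lemma}\label{basic}
A ruled deformation of slope $\tau$ has the following properties.
\begin{enumerate}
\item $M\cdot\Phi\leq M\cdot\xi/\tau$ for every nef divisor $M$ on $S$. In particular $\deg\gamma\leq d/\tau$.
\item If $f_*C$ spans an extremal ray, then so does every curve in $\Psi(S)$, and the ray is the same.
\item If $\mf q_l(E)\mc O_S=\mc O_S(-G)$, then $G\cdot\xi\geq l\sum_{E_p=E}m_p$.
\item If the centre $W$ of $E_p$ is cut out by forms of degree $e$, and $m_p>ed$, then $\Psi(S)\subset W$.
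\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) holds because $\xi-\tau\Phi$ is effective, and (2) because $\xi$ is big. For (3), push $G$ forward to $S_\Lambda$ and use that $C_0$ is nef. For (4), a form $\sigma$ of degree $e$ vanishing on $W$ but not on $\Psi(S)$ would satisfy $l\Psi^*\dv\sigma\geq G$. This would give $ed\geq m_p$.
\end{proof}

Let $\mc P_\tau$ be the Zariski closure, in the space of $(N+1)$-tuples of polynomials of degree at most $d/\tau$ over $\overline K$, of the set of $\gamma$ occurring in ruled deformations of slope at least $\tau$. We give the empty set dimension $0$. Everything rests on the following estimate.

\begin{theorem}\label{key}
If $f(C)$ is not contained in a non-lc centre, then
\[\limsup_{\tau\to0}\ \tau\dim\mc P_\tau\geq\delta.\]
\end{theorem}

\section{Producing ruled deformations}

In this section we prove Theorem \ref{key}. We keep the notation of Section \ref{s_ruled}.

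\subsection{Slopes of ideals}
Let $\mc R\supset\mc O$ be the sheaf of rings with stalk $\mc R_p$ at the anchors and $\mc O_p$ elsewhere. By the definition of an anchor, restriction to the graph is a homomorphism $\mc R\to\mc O_C$.

For an $\mc R$-module $\mc S$ of finite type, let $\overline{\mc S}$ be its image in the constant sheaf $\mc S_\eta\otimes_{\mc O_\eta}K$. This is a vector bundle on $C$. Let $\mu(\mc S)$ be its minimal Harder--Narasimhan slope, or $\infty$ if it is zero. Thus $\mu(\mc S)\geq c$ if and only if $\mc S$ has no non-zero $\mc R$-linear map to a semistable bundle of slope $<c$. This condition passes to quotients and extensions. In characteristic zero we also have $\mu(\mc S\otimes\mc S')=\mu(\mc S)+\mu(\mc S')$. The same holds over any sheaf of rings between $\mc O$ and $\mc R$.

For $a\in\mc O_\eta$ put
\[\lambda_0(a)=\sup\{\mu(\mf a):\mf a\subset\mc R\text{ an ideal of finite type},\ a\in\mf a_\eta\}.\]
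Then $\lambda_0\geq0$ and $\lambda_0(1)=0$. Taking sums and products of ideals shows that $e^{-\lambda_0}$ is an ultrametric submultiplicative seminorm. Let $\mc V$ be the compact set of semivaluations $w:\mc O_\eta\to[0,\infty]$ with $w\geq\lambda_0$. The spectral radius formula \cite[Theorem 1.3.1]{Ber} says that
\[\lambda(a):=\lim_{j\to\infty}\tfrac1j\lambda_0(a^j)=\min_{w\in\mc V}w(a).\]

\begin{lemma}\label{finite}
If $a\neq0$ then $\lambda(a)<\infty$.
\end{lemma}
\begin{proof}
Choose an integral surface in $C\times X$ which contains the graph and on which $a\neq0$. Take a resolution $T$ of it on which the ideals $(\mc I,\varpi^M)$ at the anchors are principal, and which contains a smooth curve $C'$ dominating the graph. Along $C'$ these ideals are generated by $\varpi^M$, because $\mc I$ vanishes on $C'$. So sections of $\mc R$ restrict to functions on $T$ which are regular along $C'$.

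Suppose that $a^j\in\mf a_\eta$, and let $i\leq j\ord_{C'}(a)$ be the order of $\mf a$ along $C'$. The pull back of $\overline{\mf a}$ to $C'$ has a non-zero map to $\mc O_{C'}(-iC')$. Hence $\mu(\mf a)\leq j\ord_{C'}(a)\,|C'^2|$.
\end{proof}

Choose global generators $\partial_i$ of a positive twist $T_X(e)$. We trivialize $\mc O(e)$ at the generic point of $f(C)$, and regard the $\partial_i$ as $K$-linear derivations of $\mc O_\eta$.

\begin{lemma}\label{derivation}
There is $b>0$ with $\lambda(\partial_ia)\geq\lambda(a)-b$ for all $a$ and $i$.
\end{lemma}
\begin{proof}
Each $\partial=\partial_i$ lowers the valuations $\zeta_p$ by a bounded amount. So $\partial\mc R\subset\mc R\otimes\mc L$, where $\mc L=\mc O_C(c\sum p)\boxtimes\mc O_X(e)$ with $c\gg0$. Let $b$ be the degree of $\mc L$ on the graph. If $\mf a'$ is the ideal generated by $\mf a$ and $\mc L^{-1}\partial\mf a$, then $\mf a'/\mf a$ is a quotient of $\mf a\otimes\mc L^{-1}$. Hence $\lambda_0(\partial a)\geq\lambda_0(a)-b$.

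For $w\in\mc V$ put $w'(a)=\min_j(w(\partial^ja)+jb)$. This is a semivaluation, being a Gauss valuation of $\sum\partial^ja\,t^j/j!$. We have just shown that $w'\geq\lambda_0$. So $w(\partial a)+b\geq w'(a)\geq\lambda(a)$.
\end{proof}

Given $v\in\mc V$, call $c\in\mc O_\eta\setminus0$ {\bf $\ve$-sharp} if $v(c)\leq\lambda(c)+\ve$. The next lemma is a version of the existence of peak points for uniform algebras.

\begin{lemma}\label{peak}
There is $v\in\mc V$, finite on non-zero elements, such that for all $a\neq0$ and $\ve>0$ there is $c$ with $c$ and $ca$ both $\ve$-sharp. Moreover $v(\partial_ia)\geq v(a)-b$.
\end{lemma}
\begin{proof}
Choose $c_0\in\mc O_\eta\setminus 0$ vanishing on the singular locus of $X_K$. Well-order $\mc O_\eta\setminus0$ with $c_0$ first. By compactness $\mc V$ has a lexicographically smallest element $v$. We have $v(c_0)=\lambda(c_0)<\infty$. We prove the assertions by induction on $a$.

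Let $T<v(a)$ be real. If $w\in\mc V$ is at most $v$ on all the predecessors of $a$, then $w(a)\geq v(a)$. By compactness there are predecessors $a_1,\dots,a_s$ and an integer $M>0$ such that every $w\in\mc V$ satisfies either $w(a)>T$, or $w(a_i)>v(a_i)+T/M$ for some $i$. By induction, choose $c_i$ such that $c_i$ and $c_ia_i$ are $\ve/sM$-sharp. Then $c=\prod(c_ia_i)^M$ is $\ve$-sharp. In both cases we find $w(ca)\geq v(c)+T-\ve$, so
\[\lambda(ca)\geq v(c)+T-\ve.\]
This gives the required $c$, provided that $v(a)$ is finite.

Let $P$ be a product of $j$ of the $\partial_i$. By the quotient rule, $c^{j+1}Pa$ is a sum of products of one derivative of $ca$ and $j$ derivatives of $c$, of total order $j$. By Lemma \ref{derivation} we get $v(Pa)\geq T-(j+1)\ve-jb$. Hence $v(Pa)\geq v(a)-jb$. The ideal generated by all the $Pa$ is trivial on the smooth locus, so it contains a power of $c_0$. Therefore $v(a)$ is finite.
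\end{proof}

From now on we fix this valuation $v$ of $\bb F$.

\subsection{Jet differentials}
Fix $k$. The quotient of $J_k$ by homotheties is $\operatorname{Spec}_X\mc E$, where $\mc E=\bigoplus\mc E_e$ is a sheaf of domains, graded by the action $t\mapsto ct$. Write $y_{i,j}$ for the coefficient of $t^j$ in the $i$-th coordinate of a jet. Over $\{y_\alpha\neq0\}$ the algebra $\mc E$ is generated by the $y_{i,j}/y_{\alpha,0}$, and we put $u_j=y_{\alpha,j}/y_{\alpha,0}$.

We also write $\mc E$ for the induced $\mc O$-algebra. For $a\in\bb F$, let $a_{(j)}\in\mc E_j\otimes\bb F$ be the coefficient of $t^j$ in the expansion of $a$ along the jet, with elements of $K$ treated as constants. In the same way we define $\omega_a$ for tuples in $\bb F$. If $\omega_a\neq0$, then $\mc E\otimes\bb F$ is the polynomial ring in the $k(r+1)$ variables $a_{i,(j)}$ and $u_j$, for $1\leq j\leq k$.

Let $\rho_e$ be the rank of $\mc E_e$. The exponents of one variable of weight $j$ in all the monomials of weight $e$ add up to
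\begin{equation}\label{mean}
\sum_{i\geq1}\rho_{e-ij}\sim\frac{e\rho_e}{jk(r+1)}\qquad(e\to\infty).
\end{equation}
Let $\kappa=\kappa_e$ be the sum of these numbers over $1\leq j\leq k$. Then
\begin{equation}\label{harmonic}
\kappa\sim\frac{h_k\,e\rho_e}{k(r+1)},\qquad\text{where }h_k=\sum_{j=1}^k\frac1j.
\end{equation}

Filter $\mc E_e\otimes\bb F$ by the number of factors. A change of $a$ and $\alpha$ acts on the graded pieces through its linear part. On the variables of each weight, this is block triangular with diagonal blocks $1$ and the Jacobian matrix of the change of $a$ along $\F$. So the rule
\begin{equation}\label{det}
\bigwedge(\text{monomials of weight }e)\longmapsto(a_1\cdots a_r\,\omega_a)^\kappa
\end{equation}
does not depend on $a$ or $\alpha$. Over $U$ it identifies $\det\mc E_e$ with $\mc O(\kappa K_\F)$.

\subsection{The main estimate}
Fix a non-zero rational section $\omega$ of $K_\F$ and put $D=\dv\omega+\Delta$. For tuples in $\bb F$ set $v(D_a)=v(\omega_a/\omega)+v(D)$.

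\begin{proposition}\label{estimate}
Let $\nu>\limsup\tau\dim\mc P_\tau$. For all non-zero $a_1,\dots,a_r\in\mc O_\eta$,
\[v(D_a)\geq\delta-\nu-\sum_i(v(a_i)-\lambda(a_i)).\]
\end{proposition}
\begin{proof}
We may assume that $\omega_a\neq0$. Choose $M$ and ideals $\mf a_i$ of finite type with $a_i^M\in\mf a_{i,\eta}$, such that $t_i=\mu(\mf a_i)/M$ is non-negative and as close as we like to $\lambda(a_i)$.

Let $\mc R'\subset\mc R$ be a finitely generated $\mc O$-algebra which contains, at each anchor, $\varpi^{-lm_p}\mf q_l(E_p)$ and a set of generators of each $\mf a_i$. We regard the $\mf a_i$ as ideals of $\mc R'$ with these generators. This does not change their slopes. Now take $k$ large. Let $\mc B'$ be the graded $\mc R'$-algebra generated by $\mc E$ and by the $g_{(j)}$ with $g\in\mc R'$ and $j\leq k$. It is finitely generated, and $\mc B'_\eta=\mc E_\eta$. In Steps 1 and 2, the constants $c_1$ and $O(1)$ do not depend on $k$.

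\medskip
\emph{Step 1: jets of large slope are ruled deformations.}
The generic fibre of $\overline{\mc B'}=\bigoplus\overline{\mc B'_e}$ is the coordinate ring of the scheme of jets in $J_k$ based at $x$. Let $\gamma$ be a non-constant such jet, defined over a cover $\pi:C'\to C$. For $w\in C'$ put
\[\Lambda_w=\min\{\tfrac1e\ord_wg(\gamma):e>0,\ g\in\mc B'_{e,\pi(w)}\}.\]
After a further cover, $\Lambda=\sum\Lambda_ww$ is integral. Call $\tau=\deg\Lambda/\deg\pi$ the slope of $\gamma$. The degree of $\mc O(1)$ on the induced map $C'\to\Proj\overline{\mc B'}$ is $-\deg\Lambda$.

We claim that there is an integer $c_1\geq(N+1)d$ such that, if $\tau\geq c_1/k$, then $\gamma$, viewed as a polynomial of degree at most $k$, is a ruled deformation. The coefficients of $\gamma$ satisfy
\begin{equation}\label{coeff}
\ord_w\gamma_{i,j}\geq\min_\alpha\ord_wx_\alpha+j\Lambda_w.
\end{equation}
Summing over $w$ shows that $\deg\gamma\leq d/\tau\leq dk/c_1$. Let $Q$ be one of the finitely many generators of $\mf P$. Then $Q(\gamma)$ vanishes at $t=0$ to order $k-O(1)$ and has degree $O(k/c_1)$. So it is zero if $c_1$ and $k$ are large.

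Near $w$, choose $\alpha$ attaining the minimum in \eqref{coeff}. The entries of $\gamma/x_\alpha$ are then regular on $S_\Lambda\setminus C_\infty$ and have no common zero on $C_0$. They have no common root either, because every horizontal curve other than $C_\infty$ meets $C_0$.

Finally, let $w$ lie over an anchor $p$, and let $\sigma$ be one of a fixed finite set of forms generating $\mf q_l(E_p)$. Then $g=\varpi^{-lm_p}\sigma/y_\alpha^{\deg\sigma}$ lies in $\mc R'_p$. So the expansion of $g(\gamma)$ in the fibre coordinate of $S_\Lambda$ has regular coefficients up to order $k$. The same is then true of $\varpi^{-lm_p}\sigma(\gamma/x_\alpha)$, which is a polynomial of degree at most $k$ if $c_1$ is large. This proves the claim.

\medskip
\emph{Step 2: removing these jets.}
For $j\geq c_1$ let $Z_j$ be the closure of the set of jets of slope at least $j/k$. It is defined over $K$ and is stable under $t\mapsto ct$. By Step 1 it lies in $\mc P_{j/k}$. So $\dim Z_j\leq\nu k/j+O(1)$, and $Z_j$ is empty for $j>dk$. Let $s=\dim Z_{c_1}$, so that $s\leq(N+1)dk/c_1\leq k$. For $1\leq i\leq s$ put $\tau_i=\frac1k\max\{j:\dim Z_j\geq i\}$. Then
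\begin{equation}\label{sumtau}
\sum\tau_i=\frac1k\Big(c_1s+\sum_{j>c_1}\dim Z_j\Big)\leq\nu h_k+O(1).
\end{equation}

Choose a point $q\in C$ which is not an anchor, and $\alpha$ with $y_\alpha(f(q))\neq0$. Put $e_0=k!$. Let $g_1,\dots,g_s$ be general $\bb C$-linear combinations of the elements $(y_{i,j}/y_{\alpha,0})^{e_0/j}$, $1\leq j\leq k$. They form a regular sequence in $\mc E\otimes\bb C(X)$. The closure of the projectivization of a non-empty $Z_j$ meets the fibre of $\Proj\overline{\mc B'}$ over $q$ in dimension $\dim Z_j-1$. So the $g_i$ with $i\leq\dim Z_j$ have no common zero on this intersection. Let $\mc B$ be obtained from $\mc B'$ by adjoining the elements $\varpi^{-e_0\tau_i}g_i$ at $q$.

Computing slopes with $\mc B$ in place of $\mc B'$ can only lower them. Suppose that $\gamma$ had slope in $[j/k,(j+1)/k)$ with $j\geq c_1$. For each $w$ over $q$ there is $i\leq\dim Z_j$ with $\ord_wg_i(\gamma)=e_0\Lambda_w$, and then $\tau_i\geq j/k$. So the slope of $\gamma$ drops by at least $j/k$. All the new slopes are therefore at most $c_1/k$.

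It follows that $\mc O(1)$ plus $(c_1+1)/k$ times a fibre is ample on $\Proj\overline{\mc B}$. By Serre vanishing and finite generation,
\begin{equation}\label{slopeB}
\mu(\mc B_e)\geq-(c_1+1)e/k-O_k(1)\qquad\text{for all }e.
\end{equation}

\medskip
\emph{Step 3: slopes of monomials.}
Let $I_i\subset\mc B$ be the ideal generated by the $g_{(j)}$ with $g\in\mf a_i$ and $0\leq j\leq k$. Filter $\prod I_i^{n_i}$ by the sum $J$ of the orders $j$ of its generating factors. By the Leibniz rule, the $J$-th graded piece in weight $e$ is a quotient of a sum of copies of $\bigotimes\mf a_i^{\otimes n_i}\otimes\mc B_{e-J}$. So \eqref{slopeB} gives
\begin{equation}\label{slopeI}
\mu\Big(\big(\textstyle\prod I_i^{n_i}\big)_e\Big)\geq M\sum n_it_i-(c_1+1)e/k-O_k(1).
\end{equation}

Let $w$ be a non-negative valuation on the Noetherian domain $\mc B_\eta$ with $w(I_i)=1$. Extend it to $\mc B_\eta[t]$ as a Gauss valuation with $w(t)=1/k$. The coefficients of $(\sum_{j\leq k}a_{i,(j)}t^j)^M$ lie in $I_i$ up to order $k$, so this polynomial has value at least $1$. Hence $w(a_{i,(j)})\geq1/M-j/k$. By Rees's valuation theorem \cite[Chapter 10]{HS}, the $I_i$-adic order of $a_{i,(j)}^{\,b}$ is at least $b(1/M-j/k)-o(b)$.

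Consider a monomial of weight $e$, and let $b_i$ be its total degree in the variables $a_{i,(j)}$. It lies in the generic stalk of some $\prod I_i^{n_i}$ with $n_i\geq b_i/M-e/k-o(e)$. By \eqref{slopeI} it lies in the generic stalk of a submodule $\mc S\subset\mc B_e$ of finite type with
\begin{equation}\label{slopeS}
\mu(\mc S)\geq\sum b_it_i-c_2e/k-o(e).
\end{equation}
Here $c_2=c_1+1+M\sum t_i$ does not depend on $k$, and $o(e)$ is uniform in the monomial.

\medskip
\emph{Step 4: the determinant.}
Write $D=\sum d_iD_i$ with $d_i\in\bb R$ and $D_i$ effective Cartier divisors, and put $D'=\sum\lceil\kappa d_i\rceil D_i$. By \eqref{det}, the wedge of $\rho_e$ local sections of $\mc B_e$ has the form $g\omega^\kappa$ with $g\in\bb F$. We bound the poles of $g$.

For sections of $\mc E_e$ we have $\dv g+\kappa\dv\omega\geq0$, since this holds over $U$. As $X$ is normal and $\Delta\geq0$, the function $g$ is a section of $\mc O(D')$. So in general $g$ is a section of $\mc O(D')$ with poles only along the fibres over $q$ and over the anchors.

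At $q$, the ring $\mc E\otimes\bb C(X)$ is a free graded module over $\bb C(X)[g_1,\dots,g_s]$. Use a basis made of monomials in the $g_i$ times module generators. By \eqref{mean} with $j=e_0$ and by \eqref{harmonic}, the order of the pole is at most
\[n_q=\sum_ie_0\tau_i\sum_{b\geq1}\rho_{e-be_0}=\kappa\Big(\frac{\sum\tau_i}{h_k}+o(1)\Big).\]

At an anchor $p$, take $z_i$ and $\theta_i$ for $E_p$ from Lemma \ref{frame}. The $\theta_i$ do not lower $\zeta_p$. By Taylor's formula in the coordinates $\log z_i$, every element of $\mc B_p$ is a polynomial in the $z_{i,(j)}/z_i$ and the $u_j$ whose coefficients have $\zeta_p\geq0$. Here the $u_j$ come from a chart containing $f(p)$. Thus $\zeta_p(g\omega^\kappa/\omega_z^\kappa)\geq0$. If $h$ is a local equation of $D'$, then $D'\geq\kappa D$ gives
\[\zeta_p(gh)\geq\kappa m_p\ord_{E_p}(D_z)=-\kappa m_pA(E_p).\]
So $\varpi^{n_p}gh\in\mc R_p$, where $n_p=\lceil\kappa m_pA(E_p)\rceil$.

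Hence $g$ is a section of $\mc R\otimes\mc L$, where $\mc L=\mc O_C(n_qq+\sum n_pp)\boxtimes\mc O_X(D')$. The degree of $\mc L$ on the graph is $\kappa(-\delta+\sum\tau_i/h_k+o(1))$.

Apply the wedge to the tensor product of the modules $\mc S$ of Step 3, one for each monomial, and twist by $\mc L^{-1}$. The image generates an ideal $\mf d\subset\mc R$ of finite type. By \eqref{det}, $\mf d_\eta$ contains $h\,(a_1\cdots a_r\,\omega_a/\omega)^\kappa$. For each $i$ the numbers $b_i$ add up to $\kappa$. So $v\geq\lambda_0$ and \eqref{slopeS} give
\begin{align*}
\kappa\Big(v(D_a)+\sum v(a_i)\Big)+O(1)&\geq\mu(\mf d)\\
&\geq\kappa\sum t_i-\rho_e\Big(\frac{c_2e}k+o(e)\Big)-\deg\mc L.
\end{align*}
Divide by $\kappa$ and let $e\to\infty$. By \eqref{harmonic} and \eqref{sumtau},
\[v(D_a)+\sum v(a_i)\geq\sum t_i+\delta-\nu-O(1/h_k).\]
Now let $k\to\infty$, and then let $t_i\to\lambda(a_i)$.
\end{proof}

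\begin{proof}[Proof of Theorem \ref{key}]
Suppose that $\limsup\tau\dim\mc P_\tau<\nu<\delta$. By Lemma \ref{peak}, the $\ve$-sharp elements generate the group $\bb F^*$. So every $\omega_a$ is an integral combination of forms $\omega_{a'}$ with all the $a'_i$ $\ve$-sharp. Proposition \ref{estimate} gives $v(D_a)\geq\delta-\nu-r\ve$ for all $a$ and all $\ve>0$. By this and Lemma \ref{peak}, the restriction of $v$ to $\bb C(X)$ satisfies the hypotheses of Lemma \ref{nonlc}. Its centre contains $f(C)$, because $v\geq0$ on $\mc O_\eta$. So $f(C)$ lies in a non-lc centre, a contradiction.
\end{proof}

\section{The cone theorem}

\begin{proposition}\label{short}
In the setting of Theorem \ref{key}, suppose that $\delta>0$. Then for a sequence of numbers $\tau\to0$ there are a ruled deformation $\Psi$ of slope at least $\tau$ and a cycle $Z\equiv\Psi_*\Phi$ on $X$ such that
\begin{enumerate}
\item $Z$ is a sum of at least $(\delta-o(1))/((r+1)\tau)$ tangent rational curves;
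\item $Z$ lies in every closed set containing the images of all ruled deformations; and
\item if $E_p$ is centred at a closed point and $\mf q_l(E_p)\mc O_S=\mc O_S(-G)$, then $\mf q_l(E_p)\cdot Z\geq G\cdot\Phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Theorem \ref{key}, for a sequence $\tau\to0$ some component of $\mc P_\tau$ has dimension at least $(\delta-o(1))/\tau$. It has a dense open subset $B$ consisting of polynomial curves with constant numerical class and constant contact with the ideals in (3). By density, some member of $B$ occurs in a ruled deformation of slope at least $\tau$. Lemma \ref{break} gives a degeneration of $B$ over $\overline K$. We spread it out over a cover of $C$, and let $Z$ be a general fibre. The conditions in (2) and (3) are closed, so they pass to $Z$.
\end{proof}

\begin{theorem}\label{cone}
We have
\[\NE(X)=\NE(X)_{\KF\geq0}+Z_{-\infty}+\sum\bb R_+[L],\]
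where $L$ runs over the tangent rational curves of length in $(0,r+1]$. The rays $\bb R_+[L]$ are locally discrete in the half space $\KF<0$.
\end{theorem}
\begin{proof}
Suppose that the closure $\mc C$ of the right hand side is smaller than $\NE(X)$. Then there is a nef $\bb R$-divisor $M$ which is positive on $\mc C\setminus0$ but is not ample. The divisor $\KF$ is negative on the face $M^\perp\cap\NE(X)$, away from $0$. So $B=tM-(\KF)$ is ample for some $t>0$.

Choose curves $C_j$ with $M\cdot C_j/B\cdot C_j\to0$. For $j$ large $[C_j]\notin\mc C$, so $C_j$ has positive length and lies in no non-lc centre. Fix $s,\ve>0$. Apply Proposition \ref{short} to $C_j$, with no anchors. By Lemma \ref{basic}(1) we obtain a tangent rational curve $L$ with
\[(B+sM)\cdot L\leq(r+1)\frac{(B+sM)\cdot C_j}{(B-tM)\cdot C_j}+\ve\leq r+1+2\ve,\]
provided that $j$ is large. Curves of bounded $B$-degree lie in finitely many classes. So for $s$ large and $\ve$ small we have $M\cdot L=0$, and $L$ has length $B\cdot L\in(0,r+1]$. This contradicts the choice of $M$.

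For each $\ve>0$, only finitely many of the classes $[L]$ are negative on $\KF+\ve H$. This gives local discreteness. It also shows that a negative extremal ray of $\mc C=\NE(X)$ either lies in $Z_{-\infty}$ or is one of the $\bb R_+[L]$. As $\NE(X)$ is the convex hull of its extremal rays, no closure is needed.
\end{proof}

\section{Extremal rays which meet a non-klt centre}

Let $R\not\subset Z_{-\infty}$ be a $(\KF)$-negative extremal ray. It is spanned by a curve, by Theorem \ref{cone}, and no curve in $R$ lies in a non-lc centre. There is $\beta>0$ such that every curve $L$ in $R$ has length $\beta\deg L$.

Let $W_0$ be minimal among the finite intersections of non-klt centres which contain a curve in $R$. We count $X$ as the empty intersection. Call a curve {\bf admissible} if it lies in $W_0$ and spans $R$. Call a non-klt centre {\bf external} if it does not contain $W_0$. By minimality, the external centres are exactly the non-klt centres which do not contain a given admissible curve.

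Write $W_0=\bigcap W_i$, where $W_i$ is the centre of a divisor $E_i$ with $A(E_i)\leq0$. Whenever $f$ is the normalization of an admissible curve, we include anchors $(p_i,E_i,m_i)$ at general points, with $m_i\gg0$. This is allowed by Lemma \ref{anchors}(1), and their cost is at most $0$. By Lemma \ref{basic}, all the curves in the image of a ruled deformation are then admissible. So are the components of the cycles in Proposition \ref{short}.

\begin{theorem}\label{lines}
Let $z$ be a point which lies on an admissible curve and on an external centre. Then there is an admissible tangent rational curve of type \textup{(II)} through $z$.
\end{theorem}

We first replace an external centre by a point, at a small cost.

\begin{lemma}\label{cheap}
Let $z$ be a closed point of an external centre $W$, and let $\ve_0>0$. There is a divisor $E$ with centre $z$ such that $A(E)\phi_E(L)\leq\ve_0\deg L$ for every admissible $L$.
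\end{lemma}
\begin{proof}
Let $E_0$ be a smooth divisor on a resolution of $X$, with centre $W$ and $A(E_0)\leq0$. If $W=\{z\}$, take $E=E_0$. Otherwise choose coordinates $z_1,\dots,z_n$ at a point of $E_0$ over $z$, with $E_0=\{z_1=0\}$. Let $E$ be the divisor given by the weights $(s,1,\dots,1)$.

The vector fields $z_i\partial/\partial z_i$ do not lower $\ord_E$. So the minimum in Lemma \ref{frame} is attained by one of the finitely many $r$-tuples $z_I$ of coordinates. For each of these, $\ord_E(D_{z_I})=s\ord_{E_0}(D_{z_I})+O(1)$ as $s\to\infty$. Hence $A(E)\leq sA(E_0)+O(1)$ is bounded above.

On the other hand, the ideal of $W$ is contained in $\mf q_s(E)$. If $W$ is cut out by forms of degree $e$, then $\phi_E(L)\leq e\deg L/s$ for all $L\not\subset W$. Take $s$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lines}]
Choose $0<\ve_0<\beta/4$ so small that an integer $d$ with $(\beta-3\ve_0)d\leq1$ satisfies $\beta d\leq1$. Take $E$ from Lemma \ref{cheap}, and put
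\[\Sigma=\sup\{\phi_E(L)/\deg L:L\text{ admissible}\}.\]
We have $0<\Sigma\leq1$, since some admissible curve passes through $z$ and $\phi_E(L)\leq\operatorname{mult}_zL$.

We will use the following construction twice. Let $\ve>0$ be small, and let $f$ be the normalization of an admissible curve of degree $d$ with $\phi_E>(1-\ve)\Sigma d$. At the points over $z$ choose anchors $(p,E,m_p)$ with $m_p<\phi_p(E)$ and $\sum m_p\geq(1-\ve)\Sigma d$. Their total cost is at most $\ve_0d$. Choose a level $l$ satisfying Lemma \ref{uniform}. On the blow up of $\mf q_l(E)$, with exceptional divisor $G$, put
\[M=H-\frac{1-\ve}{l\Sigma}\,G.\]
By \eqref{approx}, the strict transform of an admissible curve $L$ satisfies
\begin{equation}\label{Mnef}
M\cdot\tilde L\geq\deg L-\phi_E(L)/\Sigma\geq0.
\end{equation}
Also $M$ is positive on curves contracted to $z$. So on any ruled deformation $M$ pulls back to a nef divisor, and Lemma \ref{basic}(3) gives
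\begin{equation}\label{Msmall}
M\cdot\xi\leq d-(1-\ve)^2d\leq2\ve d.
\end{equation}

\medskip
\emph{Step 1: the supremum is attained.}
In this construction $\delta\geq\frac34\beta d$. By Lemma \ref{basic}(1) and \eqref{Msmall}, the cycle $Z$ of Proposition \ref{short} satisfies $(H+\frac1{2\ve}M)\cdot\tilde Z\leq2d/\tau$. For $\tau$ small, one of its components $L$ therefore has
\[\Big(H+\frac M{2\ve}\Big)\cdot\tilde L\leq d_0:=\frac{4(r+1)}\beta.\]
By \eqref{Mnef} we get $\deg L\leq d_0$ and $\phi_E(L)\geq\Sigma(\deg L-2\ve d_0)$.

Letting $\ve\to0$, we find admissible curves $L_j$ of a fixed degree $d_1$ with $\phi_E(L_j)\to\Sigma d_1$. For each $l$, let $T_l$ be the closed set of effective cycles $Z$ on $W_0$, in the class of the $L_j$, with $\mf q_l\cdot Z\geq l\Sigma d_1$. It contains $L_j$ for $j$ large, because $\mf q_l\cdot L_j$ is an integer which is at least $l\phi_E(L_j)$. Moreover $T_{l'}\subset T_l$ if $l$ divides $l'$. So the $T_l$ have a common point $Z$, and $\phi_E(Z)\geq\Sigma d_1$. A component $L$ of $Z$ is then admissible, with $\phi_E(L)=\Sigma\deg L$. In particular $z\in L$.

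\medskip
\emph{Step 2: ruled deformations of $L$ stay in $L$.}
Let $f:C\to L$ be the normalization, and put $d=\deg L$. Let $P\supset f^{-1}(z)$ be any finite set of points of $C$ which map into external centres. Put $E_p=E$ if $f(p)=z$. For the other $p\in P$, use Lemma \ref{cheap} to choose $E_p$ centred at $f(p)$ with $A(E_p)\phi_p(E_p)\leq\ve_0d/\#P$. Fix one more anchor $(q,E_q,m_q)$, where $q$ is general, $E_q$ is centred at $f(q)$, and $m_q$ is so small that the cost is at most $\ve_0d$.

Given $\ve>0$, put anchors $(p,E_p,m_p)$ at all $p\in P$, with
\[(1-\ve)\phi_p(E_p)\leq m_p<\phi_p(E_p).\]
Choose $l$ satisfying Lemma \ref{uniform} for all these $E_p$. Then \eqref{Msmall} holds, and
\begin{equation}\label{deltaL}
\delta\geq(\beta-3\ve_0)d>0.
\end{equation}

We claim that if $\ve$ is small then $\Psi(S)=L$ for every ruled deformation. Otherwise $\Psi(S)$ is a surface, so $H^2>0$ on $S$. Let $G'$ be the divisor on $S$ defined by the maximal ideal of $f(q)$. Then $H-G'$ is nef, and $G'\cdot\xi\geq m_q$ by Lemma \ref{basic}(3). The divisors $G$ and $G'$ are contracted to distinct points. So $M\cdot H=H^2$, $M\cdot G'=H\cdot G'=0$ and $G'^2\geq-H^2$. The divisor
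\[B=M+\ve H-\sqrt\ve\,G'\]
therefore has $B^2\geq\ve H^2>0$ and $B\cdot H>0$. By the Hodge index theorem,
\[0\leq B\cdot\xi\leq3\ve d-\sqrt\ve\,m_q.\]
This is false for $\ve$ small, which proves the claim.

\medskip
\emph{Step 3: counting.}
By Theorem \ref{key} and \eqref{deltaL}, ruled deformations exist. So $L$ is rational and tangent to $\F$, and $C=\bb P^1$.

A ruled deformation of slope at least $\tau$ lifts to a map $\psi:S_\Lambda\dashrightarrow C$. This is a morphism near $C_0$, and it restricts to $\pi$ on $C_0$. So $\psi^*p\cdot\xi=1$ for every $p\in C$, and $\psi$ has degree at most $1/\tau$ on the generic fibre.

Let $p\in P$. The fibres over $p$ are contracted by $\Psi$ and meet $C_0$, so $\psi$ contracts them to $p$. By the choice of $l$ and $m_p$ we have $lm_p\geq(1-\ve)^2\ord_p(f^*\mf q_l(E_p))$. Hence $\psi^*p$ contains $(1-\ve)^2$ times the full fibre of $S_\Lambda\to C$ over $p$. Let $Y$ be the horizontal part of $\psi^*p$ with $C_\infty$ removed. Then
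\[\tau\,Y\cdot\Phi\leq Y\cdot\xi\leq2\ve.\]

Write $\psi=(Q_0(t):Q_1(t))$ with coprime polynomials, in coordinates on $C$ for which $p=(0:1)$. We have shown that $\deg Q_0\leq2\ve/\tau$ and $\deg Q_1\leq1/\tau$. As $\psi$ determines $\gamma$, we get
\[\limsup\tau\dim\mc P_\tau\leq1+2\ve.\]
If $P$ had a second point, we could take it to be $(1:0)$. Then also $\deg Q_1\leq2\ve/\tau$, and the upper limit would be at most $4\ve$.

Compare these bounds with Theorem \ref{key} and \eqref{deltaL}, and let $\ve\to0$. We find that $P$ is a single point and that $(\beta-3\ve_0)d\leq1$. Since $P$ was arbitrary, exactly one point of $C$ maps into an external centre. By the choice of $\ve_0$, the length $\beta d$ of $L$ is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{cone}, the negative extremal rays $R\not\subset Z_{-\infty}$ are locally discrete. It remains to span each of them by a curve of type (I) or (II). If $R$ is spanned by a curve in a given non-klt centre $W$, we choose $W_0\subset W$.

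If some admissible curve meets an external centre, then Theorem \ref{lines} gives a curve of type (II) in $W_0$. Otherwise every admissible curve is disjoint from all the non-klt centres which do not contain it. Apply Proposition \ref{short} to an admissible curve of degree $d$. We have $\delta\geq\beta d$ and $\deg Z\leq d/\tau$. So some component $L$ of $Z$ has $\beta\deg L\leq r+1+o(1)$. As $\deg L$ is an integer, $L$ is of type (I) when $\tau$ is small.
\end{proof}

\end{document}
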